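\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,amscd}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\P{{\mathbb P}}
\def\Z{{\mathbb Z}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gal}{Gal}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Periodic curves and decompositions of iterates]{Periodic curves for endomorphisms of $\P^1\times\P^1$ and decompositions of iterates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_1,A_2$ be rational functions of degree $d\geq 2$, neither of which is a Latt\`es map or a conjugate of $z^{\pm d}$ or $\pm T_d$. We show that the periodic curves of $(A_1,A_2)$, apart from vertical and horizontal lines, are the images under a single semiconjugacy of the graphs of the functions $\gamma\circ S^{\circ k}$. Here $S$ is a fixed rational function and $\gamma$ runs over a finite group of M\"obius transformations. We deduce that the periods of these curves are at most $2d-2$ (at most $12$ if $d=5$), and that this bound is attained for every $d$. The main step is to show that every decomposition of an iterate of $A_i$ comes from an iterate of order at most $\log_2d+O(1)$, which is optimal up to the additive constant. We also prove that two rational functions of degree at least two whose orbits have infinite intersection share an iterate.
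\end{abstract}

\maketitle

\section{Introduction}
Given rational functions $A_1,A_2$ of degree at least two, we write $(A_1,A_2)$ for the self-map $(z_1,z_2)\mapsto(A_1(z_1),A_2(z_2))$ of $(\P^1(\C))^2$. In this paper, we determine the structure of the set of all its periodic curves. By a \emph{curve} we mean an irreducible algebraic curve in $(\P^1(\C))^2$ that projects onto both factors, and its genus is the genus of its normalization. A periodic curve can exist only if $\deg A_1=\deg A_2$. Latt\`es maps and conjugates of $z^{\pm d}$ and $\pm T_d$ are called \emph{special}. They admit periodic curves of arbitrarily large period (see \cite{per}), and our description concerns all the remaining functions.

For a non-special polynomial $A$, Medvedev and Scanlon \cite{ms} proved that every $(A,A)$-invariant curve is the graph of a polynomial commuting with $A$. The rational case was treated by Pakovich \cite{inv}. His main theorem applies to functions that are not generalized Latt\`es maps. It states that a curve is invariant exactly when it has a parametrization $(X_1,X_2)$ that extends to a solution of the system
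$$A_i\circ X_i=X_i\circ B,\quad Y_i\circ A_i=B\circ Y_i,\quad X_i\circ Y_i=A_i^{\circ n},\quad Y_i\circ X_i=B^{\circ n}.$$
For other non-special functions, periodic curves are obtained by passing to a Galois covering. In this description $B,X_i,Y_i,n$ depend on the curve, and the system is not solved.

For non-special polynomials of degree $d$, periods of curves were bounded by $d^{2d^4}/2$ in \cite{gn} and by $d^2$ in \cite{poly}. For a fixed pair of non-special rational functions, the periods were recently shown to be bounded in \cite{per}, by means of a theorem of Beaumont \cite{be} on centralizers of iterates. That bound is ineffective and depends on the pair, and it is noted in \cite{per} that no bound in terms of $d$ is known.

Our first result gives a normal form for all periodic curves at once. Let $S$ be a rational function of degree at least two, and $\Gamma$ a finite group of M\"obius transformations such that $\Gamma\circ S=S\circ\Gamma$. The functions $W=\gamma\circ S^{\circ k}$, $\gamma\in\Gamma$, $k\geq0$, form a semigroup. Formally inverting $S$, we obtain a group $\langle\Gamma,S\rangle\cong\Gamma\rtimes\Z$, each element of which is of the form $W$ or $W^{-1}$. Given rational functions $X_1,X_2$, we denote by $\cC_W$ and $\cC_{W^{-1}}$ the images of the maps
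$$t\mapsto\big(X_1(t),X_2(W(t))\big)\qquad\text{and}\qquad t\mapsto\big(X_1(W(t)),X_2(t)\big).$$
In the statements below, $c$ is an absolute constant. The proofs allow $c=4000$; we have not determined its best value.

\begin{theorem}\label{main}
Let $A_1,A_2$ be non-special rational functions of degree $d\geq2$ such that $(A_1,A_2)$ has a periodic curve. Then there exist $\Gamma,S,X_1,X_2$ as above, an integer $r\geq1$, and $B_1,B_2\in\Gamma\circ S^{\circ r}$ with the following properties.
\begin{enumerate}
\item The diagram
$$\begin{CD}
(\P^1(\C))^2 @>(B_1,B_2)>> (\P^1(\C))^2\\
@V(X_1,X_2)VV @VV(X_1,X_2)V\\
(\P^1(\C))^2 @>(A_1,A_2)>> (\P^1(\C))^2
\end{CD}$$
commutes.
\item The $(A_1,A_2)$-periodic curves are exactly the curves $\cC_\tau$, $\tau\in\langle\Gamma,S\rangle$, and $(A_1,A_2)(\cC_\tau)=\cC_{B_2\tau B_1^{-1}}$.
\item Let $H_i=\{\gamma\in\Gamma:X_i\circ\gamma=X_i\}$. Then $\cC_\tau=\cC_{\tau'}$ if and only if $\tau'\in H_2\tau H_1$. In particular, $\cC_\tau$ is invariant if and only if $B_2\tau B_1^{-1}\in H_2\tau H_1$.
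\item $|\Gamma|\leq\max(60,2d-2)$ and $\deg X_i\leq d^{\,c}$.
\end{enumerate}
If $A_1=A_2$, one can take $X_1=X_2$ and $B_1=B_2$.
\end{theorem}

The bi-degree of $\cC_\tau$ determines the coset $\Gamma\tau$. Hence there are at most $\max(60,2d-2)$ periodic curves of any given bi-degree, while the bound for invariant curves in \cite[Section 6]{inv} depends on the bi-degree. Theorem \ref{main} also leads to the exact bound for periods.

\begin{theorem}\label{period}
For non-special $A_1,A_2$ of degree $d\geq 2$, the period of an $(A_1,A_2)$-periodic curve is at most $2d-2$ if $d\neq5$, and at most $12$ if $d=5$. If $A_1,A_2$ are polynomials, it is at most $d-1$. These bounds are attained for every $d$.
\end{theorem}

Applied to graphs, Theorem \ref{main} shows that a rational function $U$ commutes with an iterate of a non-special $A$ if and only if $U\circ X=X\circ\gamma\circ S^{\circ k}$ for some $\gamma\in\Gamma$ and $k\geq0$, where $X,\Gamma,S$ depend only on $A$. This describes the commuting functions that share an iterate, the case left aside by Ritt's classification \cite{ritt}, and it refines the finiteness theorems of \cite{fin} and \cite{be}.

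We derive Theorem \ref{main} from the following result on decompositions.

\begin{theorem}\label{dec}
Let $A$ be a non-special rational function of degree $d\geq2$, and let $A^{\circ n}=X\circ Y$ with $X,Y$ rational. Then
$$X=A^{\circ i}\circ X',\qquad Y=Y'\circ A^{\circ j},\qquad X'\circ Y'=A^{\circ k}$$
for some rational functions $X',Y'$ and integers $i,j,k\geq0$ with $k\leq\log_2d+c$.
\end{theorem}

For polynomials, this is due to Zieve and M\"uller \cite{zm}, with $k\leq\log_2(d+2)$. For rational functions, a bound for $k$ in terms of $d$ and $\deg X$ is given in \cite[Theorem 1.4]{inv}. A bound in terms of $d$ alone was predicted in \cite{tame}, and was proved there when $A(x)-A(y)=0$ has no component of genus at most one besides the diagonal. Our next theorem makes this hypothesis unnecessary. It is a uniform geometric counterpart of the dynamical cancellation theorem of Bell, Matsuzawa, and Satriano \cite{bms}.

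\begin{theorem}\label{canc}
Let $A$ be a non-special rational function of degree $d\geq2$, and $u,v$ nonconstant meromorphic functions on a compact Riemann surface of genus $g$. If $A^{\circ n}\circ u=A^{\circ n}\circ v$ for some $n$, then this holds for some $n\leq\log_2d+\log_d(g+1)+c$.
\end{theorem}

The term $\log_2d$ in Theorems \ref{dec} and \ref{canc} cannot be reduced (Remark \ref{sharp}). Finally, we characterize periodicity by the genera of preimages. We write $O_A(z)$ for the forward orbit of $z$ under $A$.

\begin{theorem}\label{orb}
Let $A_1,A_2$ be non-special rational functions of degree at least two, and $\cC$ a curve. The following conditions are equivalent.
\begin{enumerate}
\item $\cC$ is $(A_1^{\circ a},A_2^{\circ b})$-invariant for some $a,b\geq1$.
\item There is $g$ such that, for every $n$, the preimage of $\cC$ under $(A_1,A_2)^{\circ n}$ has a component of genus at most $g$.
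\end{enumerate}
They are satisfied if $\cC$ contains infinitely many points of a set $O_{A_1}(z_1)\times O_{A_2}(z_2)$.
\end{theorem}

\begin{corollary}\label{gtz}
Let $A_1,A_2$ be any rational functions of degree at least two. If $O_{A_1}(z_1)\cap O_{A_2}(z_2)$ is infinite for some $z_1,z_2$, then $A_1$ and $A_2$ have a common iterate.
\end{corollary}

Corollary \ref{gtz} was proved for polynomials by Ghioca, Tucker, and Zieve \cite{gtz1}, \cite{gtz2}. In \cite{tame} it was conjectured in general, and proved for functions satisfying the hypothesis quoted above and for special functions. Intersections with a single orbit of $(A_1,A_2)$ are the subject of the dynamical Mordell--Lang conjecture; for split maps see \cite{zh}.

We work with the field generated by a generic backward orbit, as is customary in the theory of difference fields (cf. \cite{ms}). The idea of combining genera of fiber products with the Hurwitz bound comes from \cite{aol} and \cite{tame}. The main new tool is Proposition \ref{crit}, which uses an inequality of Olson for product sets in groups.

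Here is the plan of the paper. The second section contains the material on orbifolds and Galois closures. In the third section, we prove Theorems \ref{dec} and \ref{canc}. The fourth section is devoted to Theorems \ref{main} and \ref{period}, and the fifth to Theorem \ref{orb} and its corollary.

\section{Orbifolds and Galois closures}

\subsection{Orbifolds}
An orbifold $\cO$ is a function $\nu:\P^1(\C)\to\N$ equal to $1$ outside a finite set of \emph{singular} points. We set $\chi(\cO)=2-\sum_z(1-1/\nu(z))$, and write $\cO_1\preceq\cO_2$ if $\nu_1\mid\nu_2$ everywhere. An orbifold is \emph{good} unless it has exactly one singular point, or exactly two with different values of $\nu$. A rational function $A:\cO_1\to\cO_2$ is a \emph{covering map} if $\nu_2(A(z))=\nu_1(z)\deg_zA$ for all $z$, and a \emph{minimal holomorphic map} if
$$\nu_2(A(z))=\nu_1(z)\gcd\big(\deg_zA,\nu_2(A(z))\big).$$
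Minimal holomorphic maps are closed under composition and satisfy
\begin{equation}\label{chi}
\chi(\cO_1)\leq\chi(\cO_2)\deg A
\end{equation}
(see \cite[Sections 3, 4]{semi}). We need two known results. For the first, see \cite[Sections 3, 4]{mil} and \cite[Section 9]{dh}.

\begin{theorem}\label{spec}
Let $A$ be a rational function of degree at least two. If $A$ is a covering self-map of an orbifold with $\chi=0$, where the value $\nu=\infty$ is allowed, then $A$ is special. If $A\circ X=X\circ B$ with $X$ a nonconstant rational function and $B$ special, then $A$ is special. \qed
\end{theorem}

The second combines \cite[Theorem 1.2 and Lemma 6.4]{lat} with \cite[Theorem 5.1]{semi}; see also \cite[Section 2.3]{inv}.

\begin{theorem}\label{cover}
For non-special $A$ there is a good orbifold $\cO_0^A$ with $\chi(\cO_0^A)>0$ and the following properties.
\begin{enumerate}
\item If $\cO$ is good and $A^{\circ n}:\cO\to\cO$ is a minimal holomorphic map for some $n\geq1$, then $\cO\preceq\cO_0^A$.
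\item Let $\theta$ be the universal covering of $\cO_0^A$, that is, the rational Galois covering whose ramification indices are prescribed by $\cO_0^A$. Then $A\circ\theta=\theta\circ\widehat A$ for a rational function $\widehat A$, and $(\theta,\widehat A)$ is a birational parametrization of the whole curve $A(x)-\theta(y)=0$. \qed
\end{enumerate}
\end{theorem}

\subsection{Galois closures of genus zero or one}
Let $\Omega$ be an algebraic closure of $\C(z)$. A \emph{function field} is a subfield $M\neq\C$ of $\Omega$ finitely generated over $\C$. Its points and its genus $g(M)$ are those of the corresponding Riemann surface. Field embeddings fix $\C$ and act on the right. We use freely L\"uroth's theorem and Abhyankar's lemma, by which a ramification index in a compositum is the least common multiple of the indices in the factors.

Fix a function field $K_0$ and set
$$\vol M=\frac{[MK_0:K_0]}{[MK_0:M]},\qquad \kappa(M)=\frac{2g(M)-2}{\vol M}.$$
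Then $[M':M]=\vol M'/\vol M$ for $M\subseteq M'$. In particular, fields that are conjugate over a function field have the same $\vol$ and $\kappa$.

Let $N/Q$ be a Galois extension of function fields with group $G$. For $h\in G\setminus\{1\}$, let $\mu(h)$ be the number of fixed points of $h$ on $N$ divided by $\vol N$, and put $\mu(1)=0$. We view $\mu$ as a conjugation invariant measure on $G$. For $Q\subseteq M\subseteq N$, the Riemann--Hurwitz formula reads
\begin{equation}\label{rh}
\kappa(N)-\kappa(M)=\mu(\Gal(N/M))=\sum_{h\in G}\mu(h)f_M(h),
\end{equation}
where $f_M(h)$ is the proportion of the $Q$-embeddings of $M$ fixed by $h$. The second equality is obtained by averaging over the conjugates of $M$.

By \eqref{rh}, $\kappa(M)-\kappa(Q)$ is the measure of the complement of $\Gal(N/M)$. Hence $\kappa$ does not decrease in extensions, and
\begin{equation}\label{sub}
\kappa(M_1\cdots M_b)-\kappa(Q)\leq\sum_{i=1}^b\big(\kappa(M_i)-\kappa(Q)\big)
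\end{equation}
for any finite extensions $M_i$ of $Q$. The Hurwitz bound $|G|\leq84(g(N)-1)$ gives
\begin{equation}\label{hur}
\kappa(N)\geq\frac1{42\vol Q}\qquad\text{whenever }g(N)\geq2.
\end{equation}
We call an extension \emph{non-hyperbolic} if its Galois closure has genus zero or one. Our criterion for this property rests on the following theorem of Olson \cite{ol}.

\begin{theorem}\label{olson}
Let $D$ be a generating subset of a finite group $G$ with $1\in D$, and let $\Psi\subseteq G$ be nonempty. Then $|D^{-1}\Psi|\geq\min(|G|,|\Psi|+|D|/2)$. \qed
\end{theorem}

\begin{proposition}\label{crit}
Let $Q\subseteq K$ be function fields of genus zero. Let $\iota_1=\mathrm{id},\iota_2,\dots,\iota_b$ be distinct embeddings $K\to\Omega$ such that $Q$ is the set of elements fixed by all of them, and let $T$ be the compositum of their images. If $b\geq256$ and $\kappa(T)\vol K\leq b/256$, then $K/Q$ is non-hyperbolic.
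\end{proposition}

\begin{proof}
Let $N$ be the Galois closure of $K/Q$, $G$ its group, and $m=[K:Q]$. Let $D$ consist of the elements of $G$ that restrict on $K$ to one of the $\iota_i$. Then $|D|=b|G|/m$ and $D\supseteq\Gal(N/K)$. The fixed field of $D$ is therefore $Q$, so $D$ generates $G$.

For $h\neq1$, let $\Psi_h$ be the set of $\eta\in G$ such that $h$ acts nontrivially on $K^\eta$. It is nonempty, and $|\Psi_h|=(1-f_K(h))|G|$. The field $T^\eta$ is generated by the fields $K^{\delta\eta}$, $\delta\in D$, so $h$ acts nontrivially on $T^\eta$ exactly when $\eta\in D^{-1}\Psi_h$. By Theorem \ref{olson},
$$f_K(h)-f_T(h)=\frac{|D^{-1}\Psi_h|-|\Psi_h|}{|G|}\geq\min\Big(f_K(h),\frac b{2m}\Big)\geq\frac b{2m}f_K(h).$$
Integrating against $\mu$ and using \eqref{rh}, we get
$$\kappa(T)-\kappa(K)\geq\frac b{2m}\big(\kappa(N)-\kappa(K)\big)\geq\frac b{2m}\kappa(N).$$
If $g(N)\geq2$, then \eqref{hur} yields $\kappa(T)\vol K\geq b/84-2$. For $b\geq256$ this exceeds $b/256$, a contradiction.
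\end{proof}

Recall that a finite group of M\"obius transformations of order greater than $60$ is cyclic or dihedral.

\begin{lemma}\label{twelve}
Let $K/Q$ be a non-hyperbolic extension of degree greater than $60$, with $g(K)=0$ and Galois closure $N$. Then a nontrivial $h\in\Gal(N/Q)$ that has a fixed point on $N$ fixes at most $12$ of the $Q$-embeddings of $K$.
\end{lemma}

\begin{proof}
If $g(N)=0$, we have a faithful transitive action of a cyclic or dihedral group, and $h$ fixes at most two embeddings. Let $g(N)=1$. Then $h$ is a power of a generator of an inertia group over a point $p$ of $Q$, and this group has order at most six. The cycles of the generator on the embeddings correspond to the points of $K$ over $p$. If $h$ fixes a cycle pointwise, then this cycle has length at most three and its point is a branch point of $N/K$. There are at most four such branch points.
\end{proof}

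\subsection{Flat forms}
By a \emph{form} on a function field $M$ we mean a nonzero differential $w(du)^{12}$, $u,w\in M$. It is also a form on every extension of $M$. If its order at a point is $m$, then its order at a point above with ramification index $e$ is
\begin{equation}\label{ord}
e(m+12)-12.
\end{equation}
A form is \emph{flat on} $M$ if its order at each point of $M$ equals $12(1/\nu-1)$ for some $\nu\in\N\cup\{\infty\}$.

\begin{lemma}\label{flat}
\begin{enumerate}
\item If $K/Q$ is non-hyperbolic of degree greater than $60$, then some form on $Q$ is flat on both $Q$ and $K$.
\item A form that is flat on $Q$ and on extensions $M,M'$ of $Q$ is flat on $MM'$.
\item Let $M,M',Q$ lie in a function field of genus zero. Let $\omega$ be flat on $M$ and $\omega'$ flat on $M'$, with $\omega/\omega'\in Q$. If $24/\vol M+24/\vol M'<1/\vol Q$, then $\omega/\omega'$ is constant.
\end{enumerate}
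\end{lemma}

\begin{proof}
(1) On the Galois closure take $(dz)^{12}$ if it is a torus. If it is a sphere, take $(dz/z)^{12}$ in a coordinate adapted to the cyclic or dihedral group. This form is Galois invariant and has only the orders $0$ and $-12$. By \eqref{ord}, it is flat on all intermediate fields.

(2) By \eqref{ord}, flatness on an extension means that its ramification indices divide the finite values of $\nu$ on $Q$. This property passes to the compositum.

(3) Let $Z$ be the ambient field. On $M$ the form $\omega$ has no zeros, so it has $24$ poles counted with multiplicity. By \eqref{ord}, on $Z$ it has at most $24[Z:M]$ poles, and it has fewer zeros than poles. The same applies to $\omega'$ and $M'$. Thus $\omega/\omega'$ has at most $24[Z:M]+24[Z:M']<[Z:Q]$ poles on $Z$, while a nonconstant element of $Q$ has at least $[Z:Q]$.
\end{proof}

\section{Decompositions of iterates}\label{sdec}

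\subsection{The tower of a rational function}
In this section $A$ is non-special of degree $d\geq2$, and
$$\Lambda=24(d+1)\leq d^{\,7}.$$
An \emph{$A$-sequence} is a sequence $x=(x_j)_{j\in\Z}$ in $\Omega\setminus\C$ with $A(x_{j+1})=x_j$. Fix one, and set $K_j=\C(x_j)$ and $K_\infty=\bigcup_jK_j$, so that $\vol K_j=d^{\,j}$. All function fields in $K_\infty$ have genus zero. The rule $x_j^\sigma=x_{j-1}$ defines an automorphism $\sigma$ of $K_\infty$, which divides volumes by $d$. A function field $M\subset K_\infty$ is \emph{large} if it contains some $K_j$, and \emph{stable} if $M^\sigma\subseteq M$.

\begin{lemma}\label{chain}
Let $P,R$ be stable large fields, and $u\geq0$ the least integer with $R^{\sigma^u}\subseteq P$. Then $[PR:P]\geq2^u$.
\end{lemma}

\begin{proof}
The fields $P_i=PR^{\sigma^i}$ form a descending chain, and $P_i=P$ exactly for $i\geq u$. If $P_i=P_{i+1}$, then $R^{\sigma^{i+1}}\subseteq P_{i+1}^\sigma\subseteq P_{i+2}$, so $P_{i+1}=P_{i+2}$, and so on. Hence the first $u$ inclusions are strict.
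\end{proof}

\begin{lemma}\label{key}
Let $Q\subseteq V\subset K_\infty$ be function fields, one of which is $K_0$, and let $Q$ be stable. If a form $\omega$ is flat on $Q$ and on $V$, then $[V:Q]\leq\Lambda$.
\end{lemma}

\begin{proof}
The form $\omega^\sigma$ is flat on $V^\sigma$, and $\omega^\sigma/\omega\in Q$. If $[V:Q]>24(1+d)$, this ratio is constant by Lemma \ref{flat}(3). Viewing $\omega$ as a flat form on $K_0$, we see that $A^*\omega$ is proportional to $\omega$. By \eqref{ord}, the function $\nu$ of $\omega$ then satisfies $\nu(A(z))=\nu(z)\deg_zA$. It defines an orbifold with $\chi=0$, since the divisor of $\omega$ has degree $-24$. This contradicts Theorem \ref{spec}.
\end{proof}

\subsection{Cancellation}
The \emph{depth} of a curve is the least $n\geq0$, if there is one, such that $(A,A)^{\circ n}$ maps it to the diagonal. Consider curves $\cC'$ of finite depth such that
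\begin{equation}\label{adm}
g(\cC')-1\leq k(\cC'),
\end{equation}
where $k(\cC')$ is the degree of the first projection. If $(x_j,y)$ is a generic point of $\cC'$, then \eqref{adm} means that $\kappa(\C(x_j,y))\leq2d^{-j}$. Since $\kappa$ is monotone, \eqref{adm} passes to the image of $\cC'$ under $(A,A)$.

We call the images of such curves under $(A,A)^{\circ10}$ \emph{admissible}. The set $\cD$ of admissible curves contains the diagonal and is mapped into itself by $(A,A)$.

\begin{proposition}\label{depth}
Admissible curves have depth at most $\max(256,\log_2\Lambda)$. Let $I_\cD$ be the field of all $Y(x_0)\in K_0$ such that $Y(x)=Y(y)$ on every admissible curve. Then $I_\cD$ is stable and large, and either $K_{-256}\subseteq I_\cD$ or $[K_0:I_\cD]\leq\Lambda$.
\end{proposition}

\begin{proof}
Let $\cD_n$ be the finite set of admissible curves of depth at most $n$, let $b=|\cD_n|$, and define $I_n$ like $I_\cD$ using $\cD_n$. The field $I_n$ is stable, and it contains $K_{-u}$ exactly when all curves in $\cD_n$ have depth at most $u$. If $b<256$, these depths are less than $256$, since a curve of depth $u$ has $u+1$ distinct iterated images.

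Let $b\geq256$. For each $\cC\in\cD_n$, choose a curve $\cC'$ as in the definition and a generic point $(x_{10},y_\cC)$ of $\cC'$. The embeddings $x_0\mapsto A^{\circ10}(y_\cC)$ of $K_0$ are distinct, they include the identity, and their common fixed field is $I_n$. The compositum $T$ of their images lies in the compositum of the fields $K_{10}(y_\cC)$. Applying \eqref{sub} with $Q=K_{10}$, we get
$$\kappa(T)\leq 4b\,d^{-10}\leq b/256.$$
By Proposition \ref{crit}, $K_0/I_n$ is non-hyperbolic. Since $\Lambda>60$, Lemmas \ref{flat}(1) and \ref{key} give $[K_0:I_n]\leq\Lambda$. By Lemma \ref{chain}, the depths are at most $\log_2\Lambda$.

The bound on the depths does not depend on $n$. Hence $\cD=\cD_n$ for large $n$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{canc}]
The image $\cC$ of $(u,v)$ has finite depth and genus at most $g$. Let $i=\lceil\log_d(g+1)\rceil$, and let $(x_i,y)$ be a generic point of $\cC$. Then
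$$\kappa\big(\C(x_0,A^{\circ i}(y))\big)\leq\kappa(\C(x_i,y))\leq2.$$
So $(A,A)^{\circ i}(\cC)$ satisfies \eqref{adm}, and $\cC$ has depth at most $i+10+\max(256,\log_2\Lambda)$.
\end{proof}

\subsection{Two bounds for large fields}
Put $c_1=266$ and $c_2=11(c_1+8)+9$.

\begin{proposition}\label{low}
There is a stable large field $I\subseteq K_0$ with $[K_0:I]\leq\Lambda$ that is contained in every large field of volume at least $d^{\,c_1}$.
\end{proposition}

\begin{proof}
Let $M$ be large with $\vol M\geq d^{10}$, and let $\iota$ be an $M$-embedding of $Z=MK_{10}$ into $\Omega$. By \eqref{sub},
$$\kappa(ZZ^\iota)\leq2\kappa(Z)-\kappa(M)<2/\vol M\leq2d^{-10}.$$
Thus the curve with generic point $(x_{10},x_{10}^\iota)$ satisfies \eqref{adm}. It has finite depth because $M$ is large. Therefore $(x_0,x_0^\iota)$ lies on an admissible curve, and $\iota$ fixes $I_\cD$ pointwise. As $\iota$ is arbitrary, $I_\cD\subseteq M$.

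If $[K_0:I_\cD]\leq\Lambda$, take $I=I_\cD$. Otherwise $K_{-256}\subseteq I_\cD$. Applying the above to $M^{\sigma^{256}}$, we see that $I=K_0$ works.
\end{proof}

\begin{lemma}\label{dual}
Let $M$ be a large field with $\vol M\leq1/512$ and $b=[MK_0:K_0]\geq1024$. Then $MK_0/K_0$ is non-hyperbolic.
\end{lemma}

\begin{proof}
Let $N_0$ be the Galois closure of $MK_0/K_0$. By \eqref{sub}, $\kappa(N_0)\leq2b$. The $K_0$-embeddings of $MK_0$ restrict to $b$ distinct embeddings of $M$ into $N_0$, whose common fixed field is the function field $Q=M\cap K_0$. By Proposition \ref{crit}, $M/Q$ is non-hyperbolic. Let $N$ be its Galois closure, so that $N_0\subseteq NK_0$.

A nontrivial inertia element of $N_0/K_0$ lifts to an inertia element of $NK_0/K_0$, and the latter restricts to a nontrivial inertia element of $N/Q$. By Lemma \ref{twelve}, it fixes at most $12$ of our $b$ embeddings. Now \eqref{rh} for $N_0/K_0$ gives
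$$\kappa(N_0)<\kappa(N_0)-\kappa(MK_0)\leq\frac{12}b\,\mu(\Gal(N_0/K_0))=\frac{12}b\big(\kappa(N_0)+2\big).$$
Hence $\kappa(N_0)<24/(b-12)<1/42$, and $g(N_0)\leq1$ by \eqref{hur}.
\end{proof}

\begin{proposition}\label{up}
There is a stable field $F\supseteq K_0$ with $[F:K_0]\leq d^{10}$ that contains every large field of volume at most $d^{-c_2}$.
\end{proposition}

\begin{proof}
Let $\cM$ be the set of large fields of volume at most $d^{-c_2}$, and $F$ the compositum of $K_0$ and all of them. Clearly $F^\sigma\subseteq F$.

For $M\in\cM$, define $j$ by $d^{\,j+c_1}\leq\vol M<d^{\,j+c_1+1}$. By Proposition \ref{low}, $I^{\sigma^{-j}}\subseteq M$. Hence $[MK_j:M]\leq d^{\,7}$ and $[MK_j:K_j]\leq d^{\,c_1+8}$. Since $j\leq-c_2$, the last bound also holds with $K_{-c_2}$ in place of $K_j$. Consequently, a compositum of at most $11$ members of $\cM$ has volume at most
$$d^{\,11(c_1+8)-c_2}=d^{-9}\leq1/512.$$

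We may assume that $[F:K_0]\geq1024$. A proper extension has degree at least two, so there is a compositum $M_*$ of at most ten members of $\cM$ with $[M_*K_0:K_0]\geq1024$. For each $M\in\cM$, Lemma \ref{dual} applies to $MM_*$. By Lemma \ref{flat}(1), there is a form $\omega_M$ that is flat on $K_0$ and on $MM_*K_0$. These forms are proportional by Lemma \ref{flat}(3). By Lemma \ref{flat}(2), one form is therefore flat on $K_0$ and on every finite compositum of the fields $MM_*K_0$. Lemma \ref{key} now gives $[F:K_0]\leq\Lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{dec}}
We prove the following statement about fields.

\begin{theorem}\label{fields}
There is an integer $\ell\leq\log_2d+c$ such that every large field $M$ satisfies $K_a\subseteq M\subseteq K_{a+\ell}$ for some $a\in\Z$.
\end{theorem}

\begin{proof}
Let $u,v\geq0$ be the least integers with $K_{-u}\subseteq I$ and $F\subseteq K_v$. Applying a power of $\sigma$, we may assume that $d^{\,c_1}\leq\vol M<d^{\,c_1+1}$. Then Propositions \ref{low} and \ref{up} give
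$$K_{-u}\subseteq M\subseteq K_{v+c_1+c_2+1}.$$
It remains to bound $u+v$.

Put $c_3=c_1+17$ and $F'=F^{\sigma^{c_3}}=\C(w)$. Since $F'$ is stable, $w^\sigma=A'(w)$ for a rational function $A'$ of degree $d$. Writing $x_{-c_3}=X(w)$, we have $A\circ X=X\circ A'$, so $A'$ is non-special by Theorem \ref{spec}. The $A'$-sequence $(w^{\sigma^{-j}})$ defines the same $K_\infty$, the same $\sigma$, and the same large fields as $x$. Moreover,
$$\vol I/\vol F'\geq d^{-7}d^{\,c_3-10}=d^{\,c_1}.$$
By Proposition \ref{low} for $A'$, the field $I$ contains a subfield of $F'$ of index at most $\Lambda$. Hence $[F'I:I]\leq\Lambda$.

The field $P=K_{-c_3}I$ satisfies $I\subseteq P\subseteq F'I$ and $P\subseteq K_0$. By Lemma \ref{chain},
$$[P:I]\geq2^{u-c_3},\qquad [F'I:P]\geq[F'K_0:K_0]\geq2^{v-c_3}.$$
Therefore $u+v\leq\log_2\Lambda+2c_3$.
\end{proof}

If $A^{\circ n}=X\circ Y$, then $M=\C(Y(x_n))$ lies between $K_0$ and $K_n$. By Theorem \ref{fields}, $K_i\subseteq M\subseteq K_{i+k}$ with $0\leq i\leq i+k\leq n$ and $k\leq\ell$. These inclusions mean that $A^{\circ(n-i)}=X'\circ Y$ and $Y=Y'\circ A^{\circ j}$, where $j=n-i-k$. Cancelling right factors, we get $X=A^{\circ i}\circ X'$ and $X'\circ Y'=A^{\circ k}$. \qed

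\begin{remark}\label{sharp}
Let $A=z^2(z^{2^m}+1)$, $m\geq1$, and let $\zeta$ be a primitive $2^m$th root of unity. Then $A^{\circ k}(\zeta z)=\zeta^{2^k}A^{\circ k}(z)$. So $A^{\circ k}$ is a function of $Y=z^{2^m}$ exactly when $k\geq m$. Since $\deg Y<d$, the value $\log_2(d-2)$ is needed in both Theorem \ref{dec} and Theorem \ref{canc}.
\end{remark}

\section{Invariant and periodic curves}

\subsection{The field attached to a rational function}
Let $A$ be non-special of degree $d$, let $\theta,\widehat A$ be as in Theorem \ref{cover}, and let $x$ be an $A$-sequence. The function $\widehat A$ is non-special by Theorem \ref{spec}. By Theorem \ref{cover}(2), there is an $\widehat A$-sequence $(t_j)$ with $\theta(t_j)=x_j$ and $\C(t_{j+1})=\C(x_{j+1},t_j)$. Set
$$L(x)=\bigcup_j\C(t_j).$$
For $j\geq0$ we have $\C(t_j)=\C(x_j,t_0)$. Hence $L(x)$ is a Galois extension of $\bigcup_j\C(x_j)$ of degree $\deg\theta$.

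The next lemma characterizes $L(x)$ intrinsically. It is a variant of results of \cite{aol} and \cite[Section 6]{inv}.

\begin{lemma}\label{abs}
A function field $M$ lies in $L(x)$ if and only if the genera of the fields $M_j=M(x_j)$, $j\geq0$, are bounded.
\end{lemma}

\begin{proof}
Function fields in $L(x)$ have genus zero, which gives one implication. Conversely, the degrees $[M_j:\C(x_j)]$ do not increase, so they equal some $m$ for all large $j$. We consider only such $j$. The Galois closures $N_j$ of $M_j/\C(x_j)$ then satisfy $N_{j+1}=N_j(x_{j+1})$. Let $\cO_j$ be the good orbifold given by the ramification indices of $N_j/\C(x_j)$. By Abhyankar's lemma, $A:\cO_{j+1}\to\cO_j$ is a minimal holomorphic map.

The orbifold $\cO_j$ has at most $2g(M_j)+2m-2$ singular points, so the numbers $\chi(\cO_j)$ are bounded below. By \eqref{chi}, $\chi(\cO_{j+n})\leq d^{\,n}\chi(\cO_j)$, which forces $\chi(\cO_j)\geq0$. Thus $\cO_j$ has at most four singular points. Each of them is a critical value of $A^{\circ3}$, since otherwise its $d^3\geq8$ preimages would be singular for $\cO_{j+3}$. As the indices are at most $m!$, only finitely many orbifolds occur.

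Therefore $\cO_{j+n}=\cO_j$ for some $j$ and $n\geq1$, and $\cO_j\preceq\cO_0^A$ by Theorem \ref{cover}(1). It follows that $N_j(t_j)/\C(t_j)$ is unramified, hence trivial. So $M\subseteq\C(t_j)$.
\end{proof}

Let $\cC_0,\cC_1,\dots$ be curves with $(A_1,A_2)(\cC_{j+1})=\cC_j$. We can choose an $A_1$-sequence $x$ and an $A_2$-sequence $y$ such that $(x_j,y_j)$ is a generic point of $\cC_j$ for all $j\geq 0$. We call $(x,y)$ a \emph{generic point of the chain}.

\begin{corollary}\label{same}
If $A_1,A_2$ are non-special and the genera of the curves $\cC_j$ are bounded, then $L(x)=L(y)$.
\end{corollary}

\begin{proof}
For $j\geq i$ we have $\C(x_i,y_j)\subseteq\C(x_j,y_j)$. By Lemma \ref{abs}, all $x_i$ lie in $L(y)$. For nonconstant $u\in L(y)$, the fields $\C(u,x_j)$ therefore have genus zero, and $u\in L(x)$ by the same lemma. The opposite inclusion is symmetric.
\end{proof}

\subsection{The automorphism group}\label{sgroup}
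Let $G$ be the group of automorphisms of $L=L(x)$ over $\C$. We apply Section \ref{sdec} to $\widehat A$. Thus from now on $K_j=\C(t_j)$, $K_\infty=L$, and $t_j^\sigma=t_{j-1}$, so that also $x_j^\sigma=x_{j-1}$. Since automorphisms preserve degrees of extensions, the formula $\vol M^\tau=\vol M/\deg\tau$ defines a homomorphism $\deg:G\to\mathbb Q_{>0}$, and $\deg\sigma=d$.

\begin{theorem}\label{group}
The subgroup $\langle\sigma\rangle$ has finite index in $G$. The group $G$ preserves the class of large fields, and only the identity fixes $K_0$ pointwise.
\end{theorem}

\begin{proof}
Let $\tau$ fix $t_0$. For every $j\geq0$, the field $\C(t_j,t_j^\tau)$ has genus zero and $\widehat A^{\circ j}(t_j)=\widehat A^{\circ j}(t_j^\tau)$. By Theorem \ref{canc}, $\tau$ fixes $t_{j-n}$, where $n$ does not depend on $j$. Hence $\tau=1$.

By Theorem \ref{fields}, the large fields form finitely many $\langle\sigma\rangle$-orbits. In particular, there are finitely many of any given volume.

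We claim that the stabilizer $G_0$ of the field $K_0$ is finite. It acts faithfully on $K_0$ by M\"obius transformations, and it permutes the finitely many extensions of $K_0$ of degree $d^2$ in $L$. So it preserves the finite set of their branch points. This set contains the critical values of $\widehat A^{\circ2}$. There are at least three of those, since otherwise they would form a completely invariant pair for $\widehat A$, and $\widehat A$ would be conjugate to $z^{\pm d}$. The claim follows.

Now let $\tau\in G$ and $\tau_j=\sigma^{-j}\tau\sigma^j$. For all sufficiently large $j$ we have $K_j^\tau\supseteq K_0$, so that $K_0^{\tau_j}\supseteq K_{-j}$ is a large field of volume $1/\deg\tau$. There are finitely many such fields and $G_0$ is finite, so two of the $\tau_j$ coincide. Thus $\tau$ commutes with some $\sigma^n$, $n\geq1$. Then $\tau=\tau_{nk}$ for all $k$, so $K_0^\tau$ is large. Hence so are the fields $K_{-nk}^\tau$, and $\tau$ preserves largeness.

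Finally, the fields $K_0^\tau$, $\tau\in G$, lie in finitely many $\langle\sigma\rangle$-orbits. Since $G_0$ is finite, so is $[G:\langle\sigma\rangle]$.
\end{proof}

By Theorem \ref{group}, the kernel $\Gamma$ of $\deg$ is finite and the image of $\deg$ is infinite cyclic. Thus $G=\Gamma\rtimes\langle s\rangle$ with $\deg s>1$, and $\sigma\in\Gamma s^r$ for some $r\geq1$.

Let $E$ be the compositum of all large fields of volume at most $1$. By Proposition \ref{up}, $E\subseteq F^{\sigma^{-c_2}}$. So $E=\C(w)$ is a function field containing $K_0$, and
\begin{equation}\label{volE}
\vol E\leq d^{\,c_2+10}.
\end{equation}
If $\deg\tau\geq1$, then $E^\tau\subseteq E$. Hence $w^\tau=R_\tau(w)$ for a rational function $R_\tau$ of degree $\deg\tau$. We have $R_{\tau\tau'}=R_\tau\circ R_{\tau'}$, and $R_\tau$ determines $\tau$ by Theorem \ref{group}. We identify $\tau$ with $R_\tau$ and put $S=R_s$. Then $\Gamma$ is a group of M\"obius transformations, $\Gamma\circ S=S\circ\Gamma$, and $G=\langle\Gamma,S\rangle$.

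Write $x_0=X(w)$ and $B=R_\sigma$. Applying $\sigma$ to $x_0$, we get $A\circ X=X\circ B$. In particular, $B$ is non-special.

\begin{lemma}\label{bound}
We have $|\Gamma|\leq\max(60,2d-2)$. For every $\alpha\in G$ of degree $d$, the least $n\geq1$ with $\alpha^n=\sigma^n$ satisfies $n\leq2d-2$ if $d\neq5$, and $n\leq12$ if $d=5$. If $A$ is a polynomial, then $n\leq d-1$.
\end{lemma}

\begin{proof}
The number $n$ is the length of the orbit of $1$ under the permutation $\gamma\mapsto\alpha\gamma\sigma^{-1}$ of $\Gamma$. So $n\leq|\Gamma|$, and we may assume that $\Gamma\neq1$. We have $B\circ\gamma=\psi(\gamma)\circ B$, where $\psi$ is the automorphism of $\Gamma$ induced by $\sigma$.

Suppose that $\Gamma$ is cyclic of order $m\geq2$ or dihedral of order $2m\geq6$. Choose $w$ so that the cyclic subgroup of order $m$ fixes $0$ and $\infty$. This subgroup is preserved by $\psi$, so $B$ maps $\{0,\infty\}$ into itself. As $B$ is not a monomial, it has a zero or a pole in $\C^*$, and hence at least $m$ zeros or $m$ poles there. Thus $m\leq d$. In the dihedral case the other elements of $\Gamma$ interchange $0$ and $\infty$. So $B(0)\neq B(\infty)$, which gives one more zero and one more pole, and $m\leq d-1$. In both cases $|\Gamma|\leq2d-2$.

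If $A$ is a polynomial, then $X^{-1}(\infty)$ is a finite completely invariant set for $B$. Since $B$ is non-special, it has exactly one exceptional point, which we place at $\infty$. The group $\Gamma$ commutes with an iterate of $B$, so it fixes $\infty$ and is cyclic. In the argument above $B$ is now a polynomial with $B(0)=0$, whence $|\Gamma|\leq d-1$.

The remaining groups are the Klein group and the tetrahedral, octahedral, and icosahedral groups, which we denote by $\mathfrak V_4,\mathfrak A_4,\mathfrak S_4,\mathfrak A_5$. If $\gamma\in\Gamma$ fixes $p$ with multiplier $\varepsilon$, then
\begin{equation}\label{mult}
\psi(\gamma)\text{ fixes }B(p)\text{ with multiplier }\varepsilon^{\deg_pB}.
\end{equation}
So $\deg_pB$ is prime to the order of the stabilizer of $p$. The critical divisor of $B$ has degree $2d-2$ and is a sum of $\Gamma$-orbits, in which orbits with stabilizers of even order have even multiplicity. For $\mathfrak V_4$ this gives $2d-2\geq4=|\Gamma|$.

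The other three groups have trivial center. Hence $\alpha^k\sigma^{-k}\in\Gamma$ is trivial as soon as it acts trivially on $\Gamma$ by conjugation. So $n$ is at most the least common multiple of the orders of the automorphisms induced by $\alpha$ and $\sigma$, and these are both inner or both outer. The automorphism groups are $\mathfrak S_4,\mathfrak S_4,\mathfrak S_5$, and we obtain the following table.
$$\begin{array}{c|c|c|c}
\Gamma&2d-2\text{ is a sum of}&\psi\text{ inner}&\psi\text{ outer}\\ \hline
\mathfrak A_4&4,\,12&n\leq6&n\leq4\\
\mathfrak S_4&8,\,12,\,24&n\leq12&\text{none}\\
\mathfrak A_5&12,\,20,\,60&n\leq15&n\leq12
\end{array}$$
It remains to show that $\psi$ is outer for $\mathfrak A_5$ with $d=7$, and for $\mathfrak A_4$ with $d=3$.

In the first case, $\deg_pB=2$ at the fixed points of the rotations of order five. By \eqref{mult}, $\psi$ takes a rotation with multipliers $\varepsilon^{\pm1}$ to one with multipliers $\varepsilon^{\pm2}$. So it is not inner.

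In the second case, $\Gamma$ has two orbits $V_1,V_2$ of size four, and each rotation of order three fixes one point of each. The critical points of $B$ are simple and form one of these orbits, say $V_1$. Conjugation in $\Gamma$ preserves the multiplier at the fixed point in $V_1$. So if $\psi$ were inner, \eqref{mult} would give $B(V_1\cup V_2)\subseteq V_2$. Counting multiplicities, we would get $B^{-1}(V_2)=V_1\cup V_2$. Then $B$ would be a covering self-map of the orbifold with $\nu=2$ on $V_2$, contrary to Theorem \ref{spec}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Going backwards around the cycle of a periodic curve, we obtain a chain of curves of bounded genus. Let $(x,y)$ be its generic point. If $A_1=A_2$, we use the diagonal and take $y=x$. By Corollary \ref{same}, $L(x)=L(y)=L$.

We apply Section \ref{sgroup} to $A_1$ and $x$, and write $\sigma_1=\sigma$. Let $(t_j')$ be the lift of $y$ that defines $L(y)$, and $\sigma_2\in G$ its shift. Both $\sigma_i$ have degree $d$. By Theorem \ref{group}, there is $n\geq1$ such that $\rho=\sigma_1^n=\sigma_2^n$ is central in $G$.

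For sufficiently large $k$, the field $\C(t'_{nk})$ contains $K_0$. Applying $\rho^k$, we see that $\C(t_0')$ is large. Shifting the indices of $y$ and $t'$, we may assume that $1/d<\vol\C(t_0')\leq1$. Then $x_0,y_0\in E$, say $x_0=X_1(w)$ and $y_0=X_2(w)$. With $B_i=R_{\sigma_i}\in\Gamma\circ S^{\circ r}$ we obtain (1).

The curve $\cC_\tau$ has the generic point $(x_0,y_0^\tau)$. For $\deg\tau\geq1$ this is the definition, and for $\deg\tau<1$ it follows by applying $\tau^{-1}$ to both coordinates. The image of this point under $(A_1,A_2)$ is $(x_0^{\sigma_1},y_0^{\sigma_2\tau})$. Applying $\sigma_1^{-1}$, we get
$$(A_1,A_2)(\cC_\tau)=\cC_{\sigma_2\tau\sigma_1^{-1}}.$$
As $\rho$ is central, all the curves $\cC_\tau$ are periodic.

Conversely, let $\cC$ be periodic, and let $(x',y')$ be a generic point of the periodic chain starting at $\cC$. Any two $A_i$-sequences differ by an automorphism of $\Omega$. So we may assume that $x'=x$, and then $L(y')=L$ by Corollary \ref{same}. An automorphism of $\Omega$ taking $y$ to $y'$ takes $L(y)$ to $L(y')$ by Lemma \ref{abs}. It thus restricts to some $\tau\in G$, and $\cC=\cC_\tau$. This proves (2).

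An element of $\Gamma$ that fixes $x_0$ commutes with $\rho$, so it fixes all $x_j$. Since finite subgroups of $G$ lie in $\Gamma$, it follows that $H_1$ is the Galois group of $L$ over $\bigcup_j\C(x_j)$. The same holds for $H_2$ and $y$. Clearly $\cC_\tau$ depends only on $H_2\tau H_1$.

Suppose that $\cC_\tau=\cC_{\tau'}$. For each $k$, the point $(x_{nk},y_{nk}^\tau)$ is the image of $(x_0,y_0^\tau)$ under $\rho^{-k}$. So it is a generic point of $\cC_\tau$, and so is $(x_{nk},y_{nk}^{\tau'})$. The resulting isomorphisms
$$\C(x_{nk},y_{nk}^\tau)\to\C(x_{nk},y_{nk}^{\tau'}),\qquad k\geq0,$$
are compatible, and their union extends to some $h\in H_1$. Then $\tau h\tau'^{-1}$ fixes all $y_j$, so $\tau'\in H_2\tau H_1$. This proves (3).

Finally, $[\C(t_0):\C(x_0)]=|H_1|$ and $[\C(t_0'):\C(y_0)]=|H_2|$. By \eqref{volE}, we get $\deg X_i\leq d^{\,c_2+11}|\Gamma|$. Together with Lemma \ref{bound}, this proves (4). \qed

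\subsection{Proof of Theorem \ref{period}}
If $(\tau^{-1}\sigma_2\tau)^n=\sigma_1^n$, then $(A_1,A_2)^{\circ n}(\cC_\tau)=\cC_\tau$. So the upper bounds follow from Lemma \ref{bound}.

To see that they are attained, put $m=d-1$, let $\zeta$ be a primitive $2m$th root of unity, and set
$$A_1=\zeta z\,\frac{2z^m+1}{z^m+2},\qquad A_2=\frac1{A_1}.$$
For both functions, $0$ lies in an attracting cycle with nonzero multiplier, so they are non-special. If $\varepsilon^m=1$, then $A_1(\varepsilon z)=\varepsilon A_1(z)$ and $A_1(\varepsilon/z)=\zeta^2\varepsilon/A_1(z)$. Hence $(A_1,A_2)$ maps the curve $y=\varepsilon x$ to $xy=\varepsilon^{-1}$, and the latter to $y=\zeta^{-2}\varepsilon x$. The diagonal thus has period $2d-2$.

For the non-special polynomials $A_1=z(z^m+1/2)$ and $A_2=\zeta^2A_1$, the diagonal has period $d-1$.

For $d=5$, take $S=(z^5-5z)/(1-5z^4)$. It commutes with the octahedral group generated by $iz$ and $(z+1)/(z-1)$. Its eight critical points are the fixed points of the rotations of order three, and $S$ permutes them. Let $A_i=\gamma_i\circ S$, where $\gamma_1,\gamma_2$ are rotations of orders three and four. Each $A_i$ has eight periodic critical points, so it is non-special. The $n$th image of the diagonal is the graph of $\gamma_2^n\gamma_1^{-n}$, so the period is $12$. \qed

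\begin{remark}
Let $A_1,\dots,A_m$ be non-special of degrees at most $d$. Let $V\subset(\P^1(\C))^m$ be an irreducible $(A_1,\dots,A_m)$-periodic subvariety that projects onto each factor. Then the period of $V$ divides $n=\operatorname{lcm}(1,2,\dots,\max(12,2d-2))$, whatever $m$ is.

Indeed, by results of \cite{ms} in the form stated in \cite[Lemma 4.1]{per}, $V$ is a product of periodic curves with the same projection property. So we may assume that $\dim V=1$. By Corollary \ref{same}, the coordinates of a generic point of its periodic chain define a single field $L$, with shifts $\sigma_1,\dots,\sigma_m$ of equal degree. By Lemma \ref{bound}, $\sigma_i^n=\sigma_1^n$ for all $i$. So the $n$th iterate takes a generic point of $V$ to its conjugate under $\sigma_1^n$.
\end{remark}

\section{Curves and orbits}

\begin{proof}[Proof of Theorem \ref{orb}]
Assume (1). For $k\geq n$, the curve $(A_1^{\circ(ak-n)},A_2^{\circ(bk-n)})(\cC)$ has genus at most $g(\cC)$, and $(A_1,A_2)^{\circ n}$ maps it onto $\cC$. This gives (2).

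Assume (2). The components of genus at most $g$ of the successive preimages of $\cC$ form an inverse system of nonempty finite sets. So there is a chain $\cC=\cC_0,\cC_1,\dots$ of bounded genus. Let $(x,y)$ be its generic point. By Corollary \ref{same}, the shifts $\sigma_1,\sigma_2$ of $x$ and $y$ are automorphisms of the same field $L$, and both have degree greater than one. By Theorem \ref{group}, $\sigma_1^a=\sigma_2^b$ for some $a,b\geq1$. Then $(A_1^{\circ a}(x_0),A_2^{\circ b}(y_0))$ is the image of $(x_0,y_0)$ under $\sigma_1^a$, so it is a generic point of $\cC$. This gives (1).

Finally, let $\cC$ contain infinitely many points of $O_{A_1}(z_1)\times O_{A_2}(z_2)$. We argue as in \cite{tame}. Let $\mathbb K$ be a finitely generated field over which $A_1,A_2,z_1,z_2$ are defined. Both projections of $\cC$ have finite fibers. So, for each $n$, all but finitely many of these points are images of $\mathbb K$-points under $(A_1,A_2)^{\circ n}$. Some component of the $n$th preimage of $\cC$ therefore has infinitely many $\mathbb K$-points. By Faltings' theorem over finitely generated fields \cite{fa}, its genus is at most one. Thus (2) holds.
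\end{proof}

\begin{proof}[Proof of Corollary \ref{gtz}]
If at least one of $A_1,A_2$ is special, this is \cite[Theorem 1.6]{tame}. Otherwise, by Theorem \ref{orb}, the diagonal is $(A_1^{\circ a},A_2^{\circ b})$-invariant for some $a,b\geq1$. This means that $A_1^{\circ a}=A_2^{\circ b}$.
\end{proof}

\end{document}
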